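\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{example}{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\pairing}[2]{\langle #1, #2 \rangle}
\newcommand{\cond}[1]{\ensuremath{\mathsf{(#1)}}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ad}{Ad}
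\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sd}{Sd}

\begin{document}

\title[Rigidity of foliation algebras]{Rigidity of foliations with full von Neumann algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a foliation whose von Neumann algebra is a full factor is determined by that algebra, as a measured space of leaves, up to countably many possibilities. This holds for all $C^1$ foliations, in every codimension and type, and follows from a local rigidity theorem for Cartan subalgebras. As consequences, such an algebra has an almost periodic weight exactly when the foliation has a measurable projectively invariant transverse density, and its outer automorphism group bounds the codimension from below.
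\end{abstract}

\maketitle

\section{Introduction}

To a foliation $F$ on a manifold $M$, A.~Connes~\cite{Con78} attached a von Neumann algebra $W(M;F)$, which replaces the algebra of bounded measurable functions on the space of leaves. It is built from the measured equivalence relation $\cR_F$ of $F$, and the basic question is how much of $\cR_F$ it remembers. The classical answers concern the type. S.~Hurder and A.~Katok~\cite{HK} and Connes~\cite{Con86} proved that a nonzero Godbillon--Vey class forces a summand of type III. M.~Yamashita~\cite{Yam} treated foliations with a projectively invariant transverse density, in connection with a question of H.~Moriyoshi on how the periods of such a density are reflected in $W(M;F)$. When $W(M;F)$ is an injective factor, it determines $\cR_F$ by the theorem of Connes, J.~Feldman and B.~Weiss~\cite{CFW}.

Beyond the injective case, a factor can forget much of the relation which produced it~\cite{CJ,OP}. A.~Speelman and S.~Vaes~\cite{SV} even found uncountably many relations, pairwise not stably isomorphic, with the same factor. The main positive results are of two kinds. Uniqueness theorems for Cartan subalgebras, such as~\cite{PV14,HV,BIP}, apply to special classes of groups or of actions. Countability theorems, which go back to Connes~\cite{Con80} and S.~Popa~\cite{Pop06,Pop07}, require property (T) for the factor or for the Cartan inclusion. A general foliation satisfies neither kind of hypothesis.

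In this paper we show that the differentiability of the holonomy can replace these hypotheses. We assume only that $W(M;F)$ is a full factor, that is, a factor without nontrivial centralizing sequences. Our main theorem (Theorem~\ref{thm:local}) says that the algebra of functions on a transversal is then locally rigid: every Cartan subalgebra close to it is unitarily conjugate to it. It follows that \emph{a full factor is the von Neumann algebra of at most countably many foliations, up to isomorphism of their measured equivalence relations} (Theorem~\ref{thm:countable}). Some ambiguity is unavoidable, even for real analytic foliations of closed manifolds (Example~\ref{ex:duality}). Among strongly ergodic foliations, fullness is exactly the condition under which the underlying statement on Cartan subalgebras holds (Proposition~\ref{prop:converse}).

We also obtain geometric descriptions of several invariants of a full foliation algebra. The automorphisms coming from cocycles and from symmetries of $\cR_F$ form an open subgroup of $\Out(W(M;F))$ (Theorem~\ref{thm:out}). The algebra has an almost periodic weight with eigenvalues in a countable group $\Lambda$ if and only if $F$ has a measurable transverse density which is invariant up to factors in $\Lambda$ (Theorem~\ref{thm:ap}). Thus the measurable form of the hypothesis of~\cite{Yam}, and its smallest group of periods, can be read off the algebra. Finally, a connected semisimple Lie group acting outerly on $W(M;F)$ has dimension at most the codimension of $F$ (Theorem~\ref{thm:dim} and Corollary~\ref{cor:codim}). This gives factors which occur in a prescribed large codimension and in no smaller one, and factors with Cartan subalgebras which do not come from any foliation.

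The paper is organised as follows. Section~\ref{sec:prelim} contains the definitions and two consequences of fullness. In Section~\ref{sec:kernels} we magnify measures concentrated near the diagonal of the transversal. This idea was used by A.~Ioana and Y.~Shalom~\cite{IS} to prove relative property (T) in situations where the limit measure cannot exist. Here it can exist, as it does for Riemannian foliations, and the main point is to turn functions of the magnified variable into bounded operators to which fullness applies. Section~\ref{sec:local} proves local rigidity and countability, and Section~\ref{sec:aut} contains the applications.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Foliation algebras}

Let $M$ be a second countable manifold, not necessarily compact, and $F$ a $C^1$ foliation on $M$ of positive dimension and of codimension $q \ge 1$. We fix a complete transversal $T$ which is a countable disjoint union of open discs, each repeated infinitely often, and identify $T$ with a bounded open subset of $\R^q$. Let $\cR_F$ be the equivalence relation on $T$ of lying on the same leaf, endowed with the Lebesgue measure class. Up to isomorphism it does not depend on $T$. Two foliations are \emph{measurably equivalent} if their relations are isomorphic.

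We write $W(M;F)$ for the von Neumann algebra of $\cR_F$~\cite{FM}. This is the algebra of random operators on the leaves~\cite{Con78}. It agrees with the algebra of the holonomy groupoid when almost every leaf has trivial holonomy, as is the case for transversely affine and, more generally, transversely real analytic foliations.

A positive measurable density $\omega$ on $T$ has a modular function $\delta^{(\omega)}\colon \cR_F \to \R_{>0}$, its Radon--Nikodym cocycle. It defines a weight on $W(M;F)$ whose modular operator is the multiplication by $\delta^{(\omega)}$. In~\cite{Yam}, a density is called projectively invariant if its modular function is locally constant on the holonomy groupoid. We use the measurable counterpart of this notion.

\begin{dfn}
Let $\Lambda$ be a countable subgroup of $\R_{>0}$. A positive measurable density $\omega$ on $T$ is \emph{$\Lambda$-projectively invariant} if $\delta^{(\omega)}$ takes its values in $\Lambda$ almost everywhere.
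\end{dfn}

\subsection{Differentiable Cartan subalgebras}

All von Neumann algebras have separable predual. A Cartan subalgebra of a factor $N$ is a maximal abelian subalgebra $A$ which is the range of a faithful normal conditional expectation $E_A$, necessarily unique, and whose unitary normalizer $\cN(A)$ generates $N$. If $A = L^\infty(X,\mu)$, each $u \in \cN(A)$ defines a nonsingular transformation $\theta_u$ by $u^* a u = a \circ \theta_u$. We call $A$ \emph{differentiable} if it satisfies the following condition.
\begin{description}
\item[\cond{DS}] For some $q$ and some Borel probability measure $\mu$ on $\R^q$, there is an identification $A = L^\infty(\R^q,\mu)$ under which every $\theta_u$ is piecewise $C^1$. That is, there are a countable Borel partition $(X_i)$ of a conull set and $C^1$ diffeomorphisms $g_i$ between open sets of $\R^q$ such that $\theta_u = g_i$ on $X_i$.
\end{description}
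We fix such a presentation for each $u$, the trivial one if $u \in A$, and put $D\theta_u(x) = Dg_i(x)$ for $x \in X_i$.

If $W(M;F)$ is a factor, its Cartan subalgebra $L^\infty(T)$ is differentiable, because $\cR_F$ is a countable union of graphs of holonomy maps. The measure in \cond{DS} may be singular, and the relation may be twisted by a $2$-cocycle. So the results of Section~\ref{sec:local} also cover the orbit relation of a $C^1$ action of any countable group with any ergodic quasi-invariant measure.

We use the following theorem of Popa~\cite{Pop06}, in the form valid for all types given by C.~Houdayer and Vaes~\cite[Theorem~2.5]{HV}.

\begin{prop}
\label{prop:popa}
Let $A$ and $B$ be Cartan subalgebras of a factor $N$. Suppose that there are a normal, possibly nonunital, $*$-homomorphism $\beta\colon A \to B$ and a nonzero partial isometry $v \in N$ with $a v = v \beta(a)$ for all $a \in A$. Then $A$ and $B$ are unitarily conjugate.
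\end{prop}

\subsection{Full factors}

A bounded sequence $(z_n)$ in a factor $N$ is \emph{centralizing} if $\norm{z_n \psi - \psi z_n} \to 0$ for every $\psi \in N_*$. The factor is \emph{full} if each such sequence differs from a sequence of scalars by one tending to $0$ $*$-strongly. In that case $\Inn(N)$ is closed in the Polish group $\Aut(N)$, so $\Out(N)$ is a Polish group~\cite{Con74}. Fullness is unaffected by tensoring with $B(\ell^2)$.

\begin{example}
\label{ex:hopf}
Let $\Gamma$ be a torsion-free cocompact lattice of $\SL_q(\R)$, $q \ge 3$. Suspending its action on the Hopf manifold $(\R^q \setminus \{0\})/2^\Z$ gives a transversely affine foliation of a closed manifold, of the kind considered in~\cite{Yam}. Suspending its action on $S^{q-1}$ gives a transversely projective one. Both algebras are full factors by a theorem of N.~Ozawa~\cite{Oza}. Their types are III$_{2^{-q}}$ and III$_1$.
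\end{example}

\begin{example}
\label{ex:lie}
Let $G$ be a compact connected simple Lie group with trivial center, and $\Gamma$ a finitely generated dense free subgroup with algebraic entries in the adjoint representation. The left translation action has spectral gap~\cite{BdS}, so $L^\infty(G) \rtimes \Gamma$ is full~\cite{Cho}. Suspension over a closed surface whose fundamental group maps onto $\Gamma$ gives a Lie foliation of codimension $\dim G$ with full von Neumann algebra. The same holds for finite products of such pairs $(G,\Gamma)$.
\end{example}

Let $A = L^\infty(X,\mu)$ be a Cartan subalgebra of $N$, with $\mu$ a probability measure. Put $\varphi = \mu \circ E_A$, and let $\xi$ be the vector representing $\varphi$ in the positive cone of the standard bimodule $L^2(N)$. It commutes with $A$. We fix a countable strongly dense subgroup $\cG$ of $\cN(A)$ such that $\cG \cap A$ is dense in the unitary group $U(A)$.

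Let $\cC$ be the set of bounded sequences $(z_n)$ in $N$ with $\norm{z_n \xi - \xi z_n} \to 0$. It is a $*$-algebra containing all bounded sequences of $A$. For $(z_n) \in \cC$ and any bounded sequence $(y_n)$, the following facts are immediate: $\varphi(z_n y_n - y_n z_n) \to 0$; if $y_n \to 0$ strongly, then $y_n z_n \to 0$ strongly; and if $z_n \xi \to 0$, then $z_n \to 0$ $*$-strongly.

\begin{lem}
\label{lem:central}
Suppose that $N$ is full, that $(z_n) \in \cC$, and that $u^* z_n u - z_n \to 0$ strongly for all $u \in \cG$. Then $z_n - \varphi(z_n) \to 0$ strongly.
\end{lem}

\begin{proof}
For $u \in \cG$, the vectors $z_n u \xi$, $u z_n \xi$ and $u \xi z_n$ are asymptotically equal. Since $\cG\xi$ is total, $z_n \eta - \eta z_n \to 0$ for every $\eta \in L^2(N)$. Applying the modular conjugation gives the same for $z_n^*$. If $\psi(y) = \pairing{y\eta}{\eta'}$, then
\[
\psi(y z_n - z_n y) = \pairing{y(z_n \eta - \eta z_n)}{\eta'} + \pairing{y \eta}{\eta' z_n^* - z_n^* \eta'}.
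\]
Hence $(z_n)$ is centralizing.
\end{proof}

The next lemma extends this from invariant elements to invariant modules of finite rank. For strongly ergodic actions there are analogous results of Ioana and R.~Tucker-Drob~\cite{ITD} and of T.~Ibarluc\'{\i}a and T.~Tsankov~\cite{IT}.

\begin{lem}
\label{lem:finite-rank}
Suppose that $N$ is full. Let $z_n = (z_n^i)_{i=1}^d$ be a sequence of columns whose entries belong to $\cC$. Assume that for each $u \in \cG$ there is a unitary $O_u \in M_d(A)$, equal to $1$ if $u \in A$, such that $u^* z_n u - O_u z_n \to 0$ $*$-strongly. If $z_n \to 0$ weakly, then $z_n \to 0$ strongly.
\end{lem}

\begin{proof}
It suffices to treat a subsequence along which each $z_n^i (z_n^j)^*$ has a weak limit $g_{ij}$. This limit commutes with $\cG \cap A$, so it lies in $A$, and $g_{ji} = g_{ij}^*$.

Put $Z_{n,m} = \sum_i (z_n^i)^* z_m^i$. Since $O_u$ is unitary, $u^* Z_{n,m} u - Z_{n,m} \to 0$ strongly as $n,m \to \infty$. Lemma~\ref{lem:central}, applied along arbitrary sequences of pairs $(n,m)$, gives
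\[
\lim_{n,m \to \infty} \norm{(Z_{n,m} - \varphi(Z_{n,m}))\xi} = 0.
\]
For fixed $m$ we have $\lim_n \varphi(Z_{n,m}) = 0$. Therefore
\begin{align*}
0 = \lim_m \lim_n \norm{Z_{n,m}\xi}^2 &= \lim_m \sum_{i,j} \varphi\bigl((z_m^i)^* g_{ij} z_m^j\bigr) \\
&= \lim_m \sum_{i,j} \varphi\bigl(g_{ij} z_m^j (z_m^i)^*\bigr) = \sum_{i,j} \varphi(g_{ij} g_{ij}^*).
\end{align*}
So $g_{ii} = 0$, which means $(z_n^i)^* \xi \to 0$. As $(z_n^i) \in \cC$, the assertion follows.
\end{proof}

\section{Kernels near the diagonal}
\label{sec:kernels}

In this section $N$ is a full factor and $A = L^\infty(\R^q,\mu)$ is a Cartan subalgebra satisfying \cond{DS}. We set up an argument which will be used twice, for Cartan subalgebras close to $A$ and for automorphisms close to the identity.

The first ingredient is a sequence of probability measures $\lambda_n$ on $\R^q \times \R^q$ which approaches the diagonal in the following sense.
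\begin{description}
\item[\cond{AD}] Both marginals of $\lambda_n$ are absolutely continuous with respect to $\mu$, the first marginals converge to $\mu$ in norm, and $\lambda_n(S \times S^c) \to 0$ for every Borel set $S$.
\end{description}
For a sequence of functions of $(x,x')$, tightness and convergence in probability refer to the measures $\lambda_n$. A fixed measurable function of $x$ is tight, and functions of $x$ tending to $0$ in $\mu$-measure tend to $0$ in probability.

Given a countable Borel partition, \cond{AD} shows that $x$ and $x'$ lie in the same piece with probability tending to $1$. Hence $x' - x \to 0$ in probability, and for $\theta = \theta_u$ and $\epsilon > 0$ we have
\begin{equation}
\label{eq:taylor}
\lambda_n \bigl\{ |\theta x' - \theta x - D\theta(x)(x' - x)| \le \epsilon |x' - x| \bigr\} \to 1.
\end{equation}

Let $\cK$ be the space of kernels of the form
\begin{equation}
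\label{eq:kernel}
K(x,x') = \int a_s(x)\, b_s(x')\, d\sigma(s),
\end{equation}
where $\sigma$ is a finite complex measure on a standard Borel space, and $a$, $b$ are jointly Borel functions bounded by $1$. A sequence in $\cK$ is \emph{bounded} if it has such presentations with $\sup_n \norm{\sigma_n} < \infty$. The relevant example is
\[
K_n(x,x') = f(\Psi_n(x') - \Psi_n(x)),
\]
where $f$ is the Fourier transform of a finite measure on $\R^d$. This sequence is bounded for \emph{arbitrary} Borel maps $\Psi_n\colon \R^q \to \R^d$. We write $K^u(x,x') = K(\theta_u x, \theta_u x')$, and similarly for other functions of $(x,x')$. Bounded Borel functions on $\R^q$ act on $\cK$ through the first variable.

The second ingredient is a sequence of linear maps $\Op_n\colon \cK \to N$ with $\Op_n(aK) = a \Op_n(K)$, such that the following hold for every bounded sequence $(K_n)$ in $\cK$.
\begin{description}
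\item[\cond{K1}] The sequence $(\Op_n(K_n))$ belongs to $\cC$.
\item[\cond{K2}] One has $\varphi(\Op_n(K_n)) - \int K_n\, d\lambda_n \to 0$. If $K_n \to 0$ in probability, then $\Op_n(K_n) \to 0$ strongly.
\item[\cond{K3}] For $u \in \cG$, one has $u^* \Op_n(K_n) u - \Op_n(K_n^u) \to 0$ $*$-strongly.
\end{description}

Fix positive numbers $r_n$ and put $V_n = (x' - x)/r_n$. The first lemma will be used to show that $V_n$ is tight when $r_n$ is suitably chosen.

\begin{lem}
\label{lem:scale}
Suppose that the laws of $|V_n|$ converge on $[0,\infty]$, and let $c$ be the mass which the limit gives to $[0,\infty)$. Then there are $s_n > 0$ and a bounded sequence $(K_n)$ in $\cK$ such that
\begin{enumerate}
\item $\lambda_n\{|x' - x| \le 2 s_n\} \to c$,
\item $K_n - 1_{\{|x' - x| \le s_n\}} \to 0$ in probability,
\item $\Op_n(K_n) \to c$ strongly.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $t_n \to \infty$ so slowly that both $\lambda_n\{|V_n| \le t_n\}$ and $\lambda_n\{|V_n| \le t_n^3\}$ tend to $c$. Put $s_n = t_n r_n$ and $K_n = \exp(-|V_n|^2/t_n^4)$. With probability tending to $1$, either $|V_n| \le t_n$ or $|V_n| > t_n^3$. This gives (1) and (2).

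Since $D\theta_u(x)$ is invertible, \eqref{eq:taylor} implies that $t_n^{-1/2} |V_n| \le |V_n^u| \le t_n^{1/2} |V_n|$ with probability tending to $1$. So (2) also holds for $K_n^u$. By \cond{K2} and \cond{K3}, $u^* \Op_n(K_n) u - \Op_n(K_n) \to 0$ strongly, and $\varphi(\Op_n(K_n)) \to c$. Now (3) follows from \cond{K1} and Lemma~\ref{lem:central}.
\end{proof}

The following is a standard fact on measures on vector spaces.

\begin{lem}
\label{lem:metric}
To each probability measure $\kappa$ on a finite dimensional real vector space one can attach a Euclidean norm on the linear span $E$ of its support, measurably in $\kappa$ and compatibly with linear isomorphisms.
\end{lem}

\begin{proof}
The function $h(k) = \int \min(1, |\pairing{k}{v}|)\, d\kappa(v)$ on $E^*$ is continuous, vanishes only at $0$, and is nondecreasing along rays. Hence $\{h < 1/j\}$ is a bounded neighborhood of $0$ for large integers $j$. Take the least such $j \ge 1$, and define the square of the norm of $v$ as the mean of $\pairing{k}{v}^2$ over this neighborhood with respect to Haar measure.
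\end{proof}

For $t > 0$ and $w \in \R^d$, put $f_t(w) = e^{-t|w|^2} w$. This map is Lipschitz, commutes with the orthogonal group, and has components of Schwartz class.

\begin{prop}
\label{prop:tangent}
Suppose that $V_n$ is tight. After passing to a subsequence, there are $d \le q$, Borel maps $\Psi_n\colon \R^q \to \R^d$, and a measurable family of linear maps $Q(x)\colon \R^d \to \R^q$, such that $W_n = \Psi_n(x') - \Psi_n(x)$ has the following properties.
\begin{enumerate}
\item The sequence $W_n$ is tight, and $V_n - Q(x) W_n \to 0$ in probability.
\item For every $t > 0$, the column $\Op_n(f_t(W_n))$ converges strongly to an element of $A^d$.
\end{enumerate}
\end{prop}

\begin{proof}
Pass to a subsequence along which the law of $(x,V_n)$ converges weakly, and disintegrate the limit as $d\kappa_x(v)\, d\mu(x)$. Let $H(x,v)$ be bounded, Borel in $x$ and continuous in $v$. By Lusin's theorem $H$ is continuous on $C \times \R^q$ for compact sets $C$ of $\mu$-measure arbitrarily close to $1$. Since the first marginals converge in norm, it follows that
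\begin{equation}
\label{eq:young}
\int H(x,V_n)\, d\lambda_n \to \iint H(x,v)\, d\kappa_x(v)\, d\mu(x).
\end{equation}
If $(K_n)$ is bounded in $\cK$ and $K_n - H(x,V_n) \to 0$ in probability, then
\begin{equation}
\label{eq:weak-limit}
\Op_n(K_n) \to \Bigl( x \mapsto \int H(x,v)\, d\kappa_x(v) \Bigr) \quad \text{weakly}.
\end{equation}
Indeed, \cond{K3} for $u \in \cG \cap A$ shows that every weak cluster point lies in $A$. It is identified by applying \cond{K2} and~\eqref{eq:young} to $a K_n$, for $a \in A$.

First we take $K_n = \exp(i \pairing{k}{V_n})$ with $k \in \Q^q$. By~\eqref{eq:taylor} and tightness,
\begin{equation}
\label{eq:V-equivariant}
V_n^u - D\theta_u(x) V_n \to 0 \quad \text{in probability}.
\end{equation}
Passing to weak limits in \cond{K3} by means of~\eqref{eq:weak-limit}, we find that $\kappa_{\theta_u x}$ and $D\theta_u(x)_* \kappa_x$ have the same Fourier transform at $k$ for almost every $x$. Hence these measures are equal almost everywhere.

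Let $E_x$ be the span of the support of $\kappa_x$, with the Euclidean norm of Lemma~\ref{lem:metric}. Then $D\theta_u(x)$ maps $E_x$ isometrically onto $E_{\theta_u x}$. As $N$ is a factor, $d = \dim E_x$ is essentially constant. Choose a measurable family of linear maps $L(x)\colon \R^q \to \R^d$ which restrict to isometries on $E_x$, and let $Q(x)\colon \R^d \to E_x$ be the inverse isometries. The matrices
\[
O_u(x) = L(\theta_u x)\, D\theta_u(x)\, Q(x)
\]
are orthogonal, and $O_u = 1$ for $u \in A$. By~\eqref{eq:young},
\begin{equation}
\label{eq:in-E}
V_n - Q(x) L(x) V_n \to 0 \quad \text{in probability}.
\end{equation}

Next choose finitely valued Borel functions $L_n$ converging to $L$ in $\mu$-measure. By \cond{AD} and the countability of $\cG$, we can let them vary so slowly that
\[
\lambda_n\{ L_n(\theta_u x) = L_n(\theta_u x') \} \to 1 \quad (u \in \cG).
\]
Put $\Psi_n(x) = r_n^{-1} L_n(x) x$. Then $W_n^u - L(\theta_u x) V_n^u \to 0$ in probability for every $u \in \cG$. The case $u = 1$ and~\eqref{eq:in-E} give (1). Together with~\eqref{eq:V-equivariant}, the general case gives $W_n^u - O_u(x) W_n \to 0$, and therefore
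\[
f_t(W_n)^u - O_u(x) f_t(W_n) \to 0 \quad \text{in probability}.
\]
Put $z_n = \Op_n(f_t(W_n))$. By \cond{K1}--\cond{K3}, $u^* z_n u - O_u z_n \to 0$ $*$-strongly. By~\eqref{eq:weak-limit} with $H(x,v) = f_t(L(x)v)$, the sequence $z_n$ has a weak limit $z \in A^d$, and $u^* z u = O_u z$. Lemma~\ref{lem:finite-rank} applied to $z_n - z$ proves (2).
\end{proof}

\section{Local rigidity of the Cartan subalgebra}
\label{sec:local}

\begin{dfn}
\label{dfn:convergence}
Let $A$ and $B_n$ be Cartan subalgebras of a factor $N$. We say that $B_n$ \emph{converges} to $A$ if
\begin{enumerate}
\item there are faithful normal states $\varphi = \varphi \circ E_A$ and $\varphi_n = \varphi_n \circ E_{B_n}$ with $\norm{\varphi_n - \varphi} \to 0$,
\item every unitary of $A$ is a strong limit of unitaries $b_n \in B_n$,
\item every $u \in \cN(A)$ is a strong limit of unitaries $u_n \in \cN(B_n)$.
\end{enumerate}
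\end{dfn}

\begin{thm}
\label{thm:local}
Let $A$ be a differentiable Cartan subalgebra of a full factor $N$, and let $B_n$ be arbitrary Cartan subalgebras converging to $A$. Then $B_n$ is unitarily conjugate to $A$ for all large $n$.
\end{thm}

We first construct the data of Section~\ref{sec:kernels}. Replacing $\mu$ by an equivalent measure, we assume $\varphi = \mu \circ E_A$. Write $E_n = E_{B_n}$ and $B_n = L^\infty(Y_n,\mu_n)$, where $\mu_n$ is given by $\varphi_n$. Let $\xi_n$ be the vector representing $\varphi_n$ in the positive cone. It commutes with $B_n$, and $\norm{\xi_n - \xi} \to 0$ by the Powers--St{\o}rmer inequality.

The left action of $A$ and the right action of $B_n$ on $L^2(N)$ commute, and define a representation $\pi_n$ of the bounded Borel functions on $\R^q \times Y_n$. Let $\nu_n$ be the spectral measure of $\xi_n$. Since $\pairing{a \xi_n b}{\xi_n} = \varphi_n(E_n(a) b)$, its disintegration $d\nu_n = d\nu_{n,y}(x)\, d\mu_n(y)$ satisfies $E_n(a)(y) = \int a\, d\nu_{n,y}$. Put
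\[
\lambda_n = \int \nu_{n,y} \otimes \nu_{n,y}\, d\mu_n(y).
\]
Thus $x$ and $x'$ are independent samples of $\nu_{n,y}$, given $y$. For $K$ as in~\eqref{eq:kernel}, put
\[
\Op_n(K) = \int a_s E_n(b_s)\, d\sigma(s), \qquad \overline{K}(x,y) = \int K(x,x')\, d\nu_{n,y}(x').
\]
Then $\Op_n(K) \xi_n = \pi_n(\overline{K}) \xi_n$. As $\xi_n$ is separating, $\Op_n(K)$ does not depend on the presentation of $K$. Moreover
\begin{equation}
\label{eq:symbol}
\norm{\Op_n(K) \xi_n} = \norm{\overline{K}}_{L^2(\nu_n)} \le \norm{K}_{L^2(\lambda_n)}, \qquad \varphi_n(\Op_n(K)) = \int K\, d\lambda_n.
\end{equation}

\begin{lem}
\label{lem:calculus}
The measures $\lambda_n$ and the maps $\Op_n$ satisfy \cond{AD} and \cond{K1}--\cond{K3}.
\end{lem}

\begin{proof}
Both marginals of $\lambda_n$ are given by $\varphi_n|_A$. For $p = 1_S$ we have $\lambda_n(S \times S^c) = \norm{(p - E_n(p))\xi_n}^2$. This is the square of the distance from $p\xi_n$ to $B_n \xi_n$, which tends to $0$ by Definition~\ref{dfn:convergence}(2) applied to $1 - 2p$. This proves \cond{AD}.

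The operator $z = \Op_n(K)$ satisfies $\norm{z} \le \norm{\sigma}$, and
\[
z \xi_n = \int a_s \xi_n E_n(b_s)\, d\sigma(s), \qquad \xi z = \int a_s \xi E_n(b_s)\, d\sigma(s).
\]
So $\norm{z\xi - \xi z} \le 2 \norm{\sigma} \norm{\xi - \xi_n}$, which proves \cond{K1}. Condition \cond{K2} follows from~\eqref{eq:symbol}.

For \cond{K3}, put $e_n(b) = u^* E_n(b) u - E_n(u^* b u)$ for $b \in A$. We claim that $e_n(b)\xi \to 0$ uniformly for $\norm{b} \le 1$. Take $u_n \in \cN(B_n)$ converging to $u$, and put $w_n = u^* u_n$, so that $w_n \to 1$ strongly. Set $b' = u^* b u \in A$ and
\[
c = u_n^* E_n(b) u_n = E_n(u_n^* b u_n) = E_n(w_n^* b' w_n) \in B_n.
\]
Then $e_n(b) = (w_n c w_n^* - c) + E_n(w_n^* b' w_n - b')$. If a contraction $y$ commutes with a vector $\eta$ and $w$ is a unitary, then $\norm{(w y w^* - y)\eta} \le 2 \norm{(w - 1)\eta}$. Applying this to $(c,\xi_n)$ and to $(b',\xi)$, we get
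\[
\norm{e_n(b) \xi_n} \le 2 \norm{(w_n - 1)\xi_n} + 2 \norm{(w_n - 1)\xi} + 2 \norm{\xi - \xi_n},
\]
which proves the claim. Now
\[
u^* \Op_n(K) u - \Op_n(K^u) = \int (a_s \circ \theta_u)\, e_n(b_s)\, d\sigma(s).
\]
Since $e_n(b)^* = e_n(b^*)$ and $\xi$ commutes with $A$, both this operator and its adjoint send $\xi$ to vectors of norm at most $\norm{\sigma} \sup_{\norm{b} \le 1} \norm{e_n(b)\xi}$. This proves \cond{K3}.
\end{proof}

\begin{lem}
\label{lem:atom}
If $\lambda_n$ gives positive mass to the diagonal, then $B_n$ is unitarily conjugate to $A$.
\end{lem}

\begin{proof}
The measures $\nu_{n,y}$ have atoms for $y$ in a Borel set $Y'$ of positive measure. Choose a Borel map $h\colon Y' \to \R^q$ with $\nu_{n,y}(\{h(y)\}) > 0$. A $\mu$-null set is $\nu_{n,y}$-null for almost every $y$, so $\beta(a) = (a \circ h) 1_{Y'}$ defines a normal $*$-homomorphism $A \to B_n$. Apply to $\xi_n$ the spectral projection of the graph of $h$. The resulting vector $\eta$ is nonzero and satisfies $a \eta = \eta \beta(a)$ for $a \in A$. By the uniqueness of the polar decomposition $\eta = v|\eta|$, we have $a v = v \beta(a)$ for unitary $a$, hence for all $a \in A$. Proposition~\ref{prop:popa} applies.
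\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Suppose that the assertion fails. By Lemma~\ref{lem:atom}, after passing to a subsequence, every $\lambda_n$ vanishes on the diagonal. We can then choose $r_n > 0$ such that $V_n = (x' - x)/r_n$ satisfies
\begin{equation}
\label{eq:normalization}
\int \exp(-|V_n|^2)\, d\lambda_n = \tfrac{3}{4}.
\end{equation}
We work on the probability space of triples $(x,x',y)$ and pass to subsequences freely.

We first show that $V_n$ is tight. Let $c$, $s_n$ and $K_n$ be as in Lemma~\ref{lem:scale}. By~\eqref{eq:normalization}, $c \ge 3/4$. By~\eqref{eq:symbol}, $\norm{\overline{K}_n - c}_{L^2(\nu_n)} \to 0$. Hence the $\nu_{n,y}$-mass of the closed ball of radius $s_n$ around $x$ tends to $c$ in probability, and the same holds for $x'$. Two balls of mass greater than $1/2$ intersect. So $|x' - x| \le 2 s_n$ with probability tending to $1$. By Lemma~\ref{lem:scale}(1) we get $c = 1$, which is the tightness.

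Now take $\Psi_n$ and $W_n$ from Proposition~\ref{prop:tangent}, and put $H_n = f_1(W_n)$. The column $\Op_n(H_n)$ converges strongly to some $z \in A^d$. The measure $\lambda_n$ is symmetric and the kernel $H_n$ is antisymmetric, so for $a \in A$,
\[
\varphi(a z) = \lim_n \int a(x) H_n\, d\lambda_n = \lim_n \frac{1}{2} \int (a(x) - a(x')) H_n\, d\lambda_n = 0
\]
by \cond{AD}. Thus $z = 0$, and~\eqref{eq:symbol} gives $\norm{\overline{H}_n}_{L^2(\nu_n)} \to 0$.

Let $m_n(y) \in \R^d$ be the vector of least medians of the coordinates of $\Psi_n$ under $\nu_{n,y}$. Put $U_n = \Psi_n(x) - m_n(y)$ and $U_n' = \Psi_n(x') - m_n(y)$, so that $W_n = U_n' - U_n$. By conditional independence, the probability that a coordinate of $U_n$ exceeds $t$ in absolute value is at most twice the corresponding probability for $W_n$. Hence $U_n$ and $U_n'$ are tight.

Let $\chi\colon \R^d \to \R^d$ be the coordinatewise arctangent, and consider
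\[
\Phi(w,w') = \pairing{\chi(w') - \chi(w)}{f_1(w' - w)}.
\]
This function is continuous, nonnegative, and positive off the diagonal. By the symmetry between $x$ and $x'$, the expectation of $\Phi(U_n,U_n')$ equals
\[
-2 \int \pairing{\chi(U_n)}{\overline{H}_n}\, d\nu_n,
\]
which tends to $0$. Since $(U_n,U_n')$ is tight, $W_n \to 0$ in probability. By Proposition~\ref{prop:tangent}(1), $V_n \to 0$ in probability. This contradicts~\eqref{eq:normalization}.
\end{proof}

\begin{rmk}
The last step depends on working over the reals, and the $p$-adic analogue of the theorem is false. Consider the full factor $L^\infty(\Z_p^3) \rtimes (\Z^3 \rtimes \SL_3(\Z))$. As in the example of Ozawa and Popa~\cite{OP}, the subalgebra $A = L^\infty(\Z_p^3)$ and the group algebra of $\Z^3$ are nonconjugate Cartan subalgebras. Let $B_n$ be generated by the functions on $(\Z/p^n\Z)^3$ and the translations in $p^n \Z^3$. These Cartan subalgebras converge to $A$, but each is conjugate to the group algebra of $\Z^3$.
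\end{rmk}

\subsection{Countability}

We now combine Theorem~\ref{thm:local} with a separability argument in the manner of~\cite{Con80,Pop07}.

\begin{thm}
\label{thm:countable}
A full factor $N$ has at most countably many differentiable Cartan subalgebras up to unitary conjugacy. In particular, the $C^1$ foliations $(M;F)$ with $W(M;F) \simeq N$, of all dimensions and codimensions, fall into at most countably many measurable equivalence classes.
\end{thm}

\begin{proof}
Suppose that there is an uncountable family of pairwise nonconjugate differentiable Cartan subalgebras. For each member $B$, choose a faithful normal state invariant under $E_B$, a dense sequence in $U(B)$, and a dense sequence in $\cN(B)$. These data give distinct points of the separable metrizable space $N_* \times U(N)^\N \times U(N)^\N$. One of the points is therefore a limit of a sequence of the others. The corresponding subalgebras converge in the sense of Definition~\ref{dfn:convergence}, which contradicts Theorem~\ref{thm:local}.

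An isomorphism $W(M;F) \simeq N$ carries $L^\infty(T)$ to a differentiable Cartan subalgebra of $N$, and this inclusion determines $\cR_F$~\cite{FM}. This proves the second assertion.
\end{proof}

\section{Automorphisms and transverse geometry}
\label{sec:aut}

In this section $N = W(M;F)$ is a factor, $A = L^\infty(T,\mu)$ with $\mu$ a probability measure in the Lebesgue class, and $\cR = \cR_F$. Let $[\cR]$ be the full group of $\cR$, and $\Aut(N;A)$ the closed subgroup of automorphisms preserving $A$. By~\cite{FM},
\[
\Aut(N;A) = Z^1(\cR,\T) \rtimes \Aut(\cR), \quad \Aut(N;A) \cap \Inn(N) = B^1(\cR,\T) \rtimes [\cR].
\]
The subgroups $Z^1(\cR,\T)$ and $\Aut(\cR)$ are closed in $\Aut(N)$, and we give them the induced topologies. On the cocycles this is convergence in measure. If $N$ is full, the groups $H^1(\cR,\T)$ and $\Out(\cR) = \Aut(\cR)/[\cR]$ are Polish. We repeatedly use the fact that a continuous surjective homomorphism of Polish groups is open.

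\begin{thm}
\label{thm:out}
If $W(M;F)$ is a full factor, the natural homomorphism
\[
H^1(\cR_F,\T) \rtimes \Out(\cR_F) \to \Out(W(M;F))
\]
is a homeomorphism onto an open subgroup, which has countable index.
\end{thm}

\begin{proof}
If $\alpha_n \to \Id$ in $\Aut(N)$, then $\alpha_n(A)$ converges to $A$, with $\varphi_n = \varphi \circ \alpha_n^{-1}$. By Theorem~\ref{thm:local}, $\alpha_n \in \Inn(N) \Aut(N;A)$ for large $n$. So the image is open. It is therefore closed and of countable index. The homomorphism is continuous and injective, hence a homeomorphism onto this Polish group.
\end{proof}

Recall that $\cR$ is \emph{strongly ergodic} if every bounded, asymptotically $[\cR]$-invariant sequence in $A$ is asymptotically constant in measure.

\begin{prop}
\label{prop:converse}
Suppose that $\cR_F$ is strongly ergodic. Then $W(M;F)$ has at most countably many differentiable Cartan subalgebras up to unitary conjugacy if and only if it is full.
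\end{prop}

\begin{proof}
One direction is Theorem~\ref{thm:countable}. Conversely, assume the countability. The image of $U(N) \rtimes \Aut(N;A) \to \Aut(N)$ is then an analytic subgroup of countable index. By Pettis's theorem it is open, and so the homomorphism is an open map.

Every centralizing sequence is a linear combination of centralizing sequences of unitaries $z_n$ with $\norm{z_n - 1} \le 1/2$. For such a sequence $\Ad z_n \to \Id$, so there are unitaries $w_n \to 1$ with $v_n = w_n^* z_n \in \cN(A)$ for large $n$. Since $(z_n) \in \cC$, we have $v_n - z_n \to 0$ strongly. Now $|E_A(v_n)|$ is a projection, whereas $|E_A(z_n)| \ge 1/2$. Hence both tend to $1$ in measure, and $(z_n - E_A(z_n))\xi \to 0$. The sequence $E_A(z_n)$ is asymptotically invariant, hence asymptotically constant. Thus $N$ is full.
\end{proof}

\subsection{Projectively invariant densities}

A faithful normal semifinite weight is \emph{$\Lambda$-almost periodic} if its modular operator is diagonalizable with eigenvalues in $\Lambda$~\cite{Con74}. For $\Lambda = \{1\}$, the next theorem is the familiar correspondence between traces and invariant transverse measures.

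\begin{thm}
\label{thm:ap}
Suppose that $W(M;F)$ is a full factor, and let $\Lambda$ be a countable subgroup of $\R_{>0}$. Then $W(M;F)$ has a $\Lambda$-almost periodic weight if and only if $F$ has a $\Lambda$-projectively invariant measurable transverse density.
\end{thm}

\begin{proof}
The weight of such a density is $\Lambda$-almost periodic. Conversely, let $\psi$ be a $\Lambda$-almost periodic weight, and $\delta$ the modular function of $\mu$. Let $K$ be the compact dual of the discrete group $\Lambda$. The homomorphism $\iota\colon \R \to K$ given by $\pairing{\iota(t)}{\lambda} = \lambda^{it}$ has dense range. The modular group of $\psi$ extends along $\iota$ to a continuous action of $K$. By Connes's Radon--Nikodym theorem, the class of $\sigma^\psi_t$ in $\Out(N)$ is that of the cocycle $\delta^{it}$. By Theorem~\ref{thm:out}, $H^1(\cR,\T)$ is a closed topological subgroup of $\Out(N)$. We thus obtain a continuous homomorphism
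\[
\rho\colon K \to H^1(\cR,\T), \qquad \rho(\iota(t)) = [\delta^{it}].
\]

We next lift $\rho$ to the cocycles. Choose a Borel family $c_k \in Z^1(\cR,\T)$ representing $\rho(k)$, and a measurable $\T$-valued function $m(k,l,x)$ such that $c_k c_l c_{kl}^{-1}$ is the coboundary of $m(k,l,\cdot)$. By ergodicity, the functions
\[
\frac{m(k,l,x)}{m(l,k,x)}, \qquad \frac{m(k,l,x)\, m(kl,j,x)}{m(k,lj,x)\, m(l,j,x)}
\]
are essentially constant in $x$. By Fubini's theorem there is a point $x_0$ at which they take these constant values for almost every $(k,l,j)$. After dividing $m$ by $m(k,l,x_0)$, the function $m(\cdot,\cdot,x)$ is a symmetric measurable $2$-cocycle on $K$ for almost every $x$.

Such a cocycle defines a compact abelian extension of $K$ by $\T$~\cite{Moo}, which splits by Pontryagin duality. Hence $m(k,l,x) = b(k,x) b(l,x) b(kl,x)^{-1}$ almost everywhere, for some $\T$-valued function $b$. The class of $b(\cdot,x)$ is unique up to the countable group $\Lambda$, so $b$ can be chosen jointly measurable. Dividing $c_k$ by the coboundary of $b(k,\cdot)$, we arrange that $c_k c_l = c_{kl}$ for almost every $(k,l)$.

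For almost every $\gamma \in \cR$, the function $k \mapsto c_k(\gamma)$ now agrees almost everywhere with a character $\delta'(\gamma) \in \Lambda$, and $\delta'$ is a cocycle. The continuous map $k \mapsto [\pairing{k}{\delta'}]$ agrees with $\rho$ almost everywhere, hence everywhere. Taking $k = \iota(t)$, we see that $(\delta/\delta')^{it}$ is a coboundary for every $t$. By a theorem of C.~C.~Moore and K.~Schmidt~\cite{MS}, this implies that $\delta/\delta'$ is a coboundary. So $\delta'$ is the modular function of a density equivalent to $\mu$.
\end{proof}

\begin{rmk}
A full type III factor with an almost periodic weight has a smallest possible group $\Lambda$, which is Connes's invariant $\Sd$~\cite{Con74}. So $\Sd(W(M;F))$ is the smallest group of periods of a measurable projectively invariant density of $F$. This gives a measurable answer to the question of Moriyoshi discussed at the end of~\cite{Yam}, for full factors and without any ergodicity condition on the measure preserving holonomies.

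Likewise, Theorem~\ref{thm:out} shows that the invariant $\tau(W(M;F))$, the weakest topology making the modular homomorphism $\R \to \Out(W(M;F))$ continuous, is the weakest one making $t \mapsto [\delta^{it}] \in H^1(\cR_F,\T)$ continuous. Houdayer, A.~Marrakchi and P.~Verraedt~\cite{HMV} proved such equalities of invariants for free strongly ergodic actions of bi-exact groups; see also~\cite{Mar} for actions of hyperbolic groups, and for the obstruction to the analogous lifting for general factors. Problem~2 of~\cite{HMV} asks for a relation which is not almost periodic but whose factor is almost periodic and, if possible, full. By Theorem~\ref{thm:ap}, a full example cannot come from a foliation.
\end{rmk}

\subsection{Invariant vector fields and the codimension}

Let $\fv$ be the space of measurable holonomy invariant vector fields on $T$, modulo null sets. The space of linear relations among the values at $x$ of finitely many elements of $\fv$ is an invariant function of $x$, hence constant. Thus linearly independent elements of $\fv$ are independent at almost every point, and $\dim \fv \le q$.

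\begin{thm}
\label{thm:dim}
Suppose that $W(M;F)$ is a full factor.
\begin{enumerate}
\item Some neighborhood of the identity in $\Out(\cR_F)$ contains no nontrivial subgroup. If $\fv = 0$, then $\Out(\cR_F)$ is discrete.
\item If a Lie group $G$ admits a continuous homomorphism to $\Out(\cR_F)$ with discrete kernel, then $\dim G \le \dim \fv \le q$.
\end{enumerate}
\end{thm}

For translation actions on groups and their homogeneous spaces, much more precise descriptions of $\Out(\cR)$ are due to Ioana~\cite{Ioa}.

We record three properties of a sequence $\alpha_n \to \Id$ in $\Aut(\cR)$. First, $\mu\{\alpha_n \theta \ne \theta \alpha_n\} \to 0$ for $\theta \in [\cR]$. Second, $(\alpha_n)_*\mu \to \mu$ in norm, and $g_n \circ \alpha_n \to g$ in measure whenever $g_n \to g$ in measure. Third, if $N$ is full and $\alpha_n \in [\cR]$, then
\begin{equation}
\label{eq:uniform}
\mu\{x \mid \alpha_n x \ne x\} \to 0.
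\end{equation}
The last holds because $[\cR]$ is Polish in its uniform topology and maps continuously and bijectively onto a closed subgroup of $\Aut(\cR)$.

If $\alpha \in \Aut(\cR) \setminus [\cR]$, then $\alpha x \ne x$ almost everywhere by ergodicity. So there is a unique $\ell(\alpha) > 0$ such that $V(\alpha)(x) = (\alpha x - x)/\ell(\alpha)$ satisfies $\int \exp(-|V(\alpha)|^2)\, d\mu = 3/4$. The function $\ell$ is bounded because $T$ is, and $\alpha \mapsto V(\alpha)$ is continuous for convergence in measure. Put
\[
\Sigma = \Bigl\{ v \in \fv \Bigm| \int \exp(-|v|^2)\, d\mu = \tfrac{3}{4} \Bigr\}.
\]
This is a symmetric topological sphere in $\fv$, meeting each ray once.

\begin{lem}
\label{lem:displacement}
Suppose that $N$ is full, $\alpha_n \to \Id$ and $\alpha_n \notin [\cR]$. Then a subsequence of $V(\alpha_n)$ converges in measure to an element of $\Sigma$.
\end{lem}

\begin{proof}
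Let $\lambda_n$ be the law of $(x,\alpha_n x)$, let $\Op_n(K)$ be the function $K(x,\alpha_n x) \in A$, and put $r_n = \ell(\alpha_n)$. The first two properties above give \cond{K3} and \cond{AD}, while \cond{K1} and \cond{K2} are clear. Pass to a subsequence and apply Lemma~\ref{lem:scale}. Here $\Op_n(K_n)$ is asymptotically a projection and $c \ge 3/4$. So $c = 1$ and $V_n$ is tight.

By Proposition~\ref{prop:tangent}, along a subsequence, $f_t(W_n(x,\alpha_n x))$ converges in measure for every $t > 0$. Since $W_n$ is tight and $f_t$ tends to the identity locally uniformly as $t \to 0$, the sequence $W_n(x,\alpha_n x)$ is Cauchy in measure. Hence $V(\alpha_n)$ converges to some $v$.

By~\eqref{eq:V-equivariant} and the first property above, $v(\theta_u x) = D\theta_u(x) v(x)$ for $u \in \cG$. The graphs of these $\theta_u$ cover $\cR$ up to a null set, and two $C^1$ maps have the same derivative almost everywhere on the set where they agree. Thus $v \in \Sigma$.
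\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
If $\fv = 0$, then $\Sigma$ is empty, and Lemma~\ref{lem:displacement} shows that $[\cR]$ is open. Both assertions follow. So assume that $k = \dim \fv \ge 1$. Let $\cU_n$ be a decreasing basis of open neighborhoods of $\Id$ in $\Aut(\cR)$.

(1) Suppose that the image of each $\cU_n$ contains a nontrivial subgroup $H_n$. Lift each element of $H_n$ to $\cU_n$, the identity being lifted to $\Id$, and put $\ell(\Id) = 0$. Among these lifts choose $\alpha_n$ such that $\ell(\alpha_n)$ is at least $3/4$ of the supremum of $\ell$ over them. Let $\beta_n$ be the chosen lift of the class of $\alpha_n^2$. We may assume $V(\alpha_n) \to v \in \Sigma$. By~\eqref{eq:uniform}, $\beta_n = \alpha_n^2$ off sets of measure tending to $0$. Therefore $(\beta_n x - x)/\ell(\alpha_n)$ has the same limit in measure as $V(\alpha_n) \circ \alpha_n + V(\alpha_n)$, namely $2v$. It follows that $\ell(\beta_n)/\ell(\alpha_n) \to 2$, whereas this ratio is at most $4/3$.

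(2) Let $\rho$ be the homomorphism and suppose $\dim G > k$. Projecting radially the facets of a simplex around $0$ in $\fv$, we cover $\Sigma$ by $k + 1$ compact sets without antipodal pairs. Thicken them to open sets $P_0, \ldots, P_k$ of the space of measurable vector fields, so that no closure $\overline{P_i}$ contains a pair $\pm v$ with $v \in \Sigma$.

In a $(k+1)$-dimensional subspace of the Lie algebra of $G$, take a sphere $S_n$ centered at $0$, so small that $\rho(\exp S_n)$ lies in the image of $\cU_n$ and avoids the identity. Let $S_{n,i}$ be the set of $X \in S_n$ such that $\rho(\exp X)$ has a lift $\alpha \in \cU_n$ with $V(\alpha) \in P_i$. These $k+1$ sets are open, because the quotient map is open. By Lemma~\ref{lem:displacement} they cover the $k$-sphere $S_n$ for large $n$. By the Lyusternik--Shnirelman theorem one of them contains an antipodal pair.

Passing to a subsequence, we get $\alpha_n, \beta_n \to \Id$ with $\beta_n \alpha_n \in [\cR]$, such that $V(\alpha_n) \to v$ and $V(\beta_n) \to v'$ with $v, v' \in \Sigma \cap \overline{P_i}$ for a single $i$. By~\eqref{eq:uniform}, off sets of measure tending to $0$,
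\[
\ell(\beta_n)\, V(\beta_n) \circ \alpha_n = -\ell(\alpha_n)\, V(\alpha_n).
\]
Hence $v'$ is a negative multiple of $v$, that is, $v' = -v$. This contradicts the choice of $P_i$.
\end{proof}

\begin{cor}
\label{cor:codim}
Let $N$ be a full factor isomorphic to the von Neumann algebra of a $C^1$ foliation of codimension $q$.
\begin{enumerate}
\item If a connected semisimple Lie group $G$ admits a continuous homomorphism to $\Out(N)$ with discrete kernel, then $\dim G \le q$.
\item There is a neighborhood of the identity in $\Out(N)$ in which every subgroup is abelian.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:out}, an open subgroup of $\Out(N)$ maps continuously to $\Out(\cR_F)$ with abelian kernel. This and Theorem~\ref{thm:dim}(1) give (2). In (1), the image of $G$ lies in that open subgroup. The Lie algebra of the kernel of $G \to \Out(\cR_F)$ is an abelian ideal, hence zero, and Theorem~\ref{thm:dim}(2) applies.
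\end{proof}

\begin{example}
In Example~\ref{ex:lie}, $G$ acts on the foliation algebra by right translations. If $g \in G$ acts by an inner automorphism, then $x g x^{-1} \in \Gamma$ for almost every $x$. So the centralizer of $g$ is open, and $g = e$. By Corollary~\ref{cor:codim}(1), this factor is not the algebra of any foliation of codimension less than $\dim G$. Products of simple groups of dimensions $3$, $8$ and $10$ give, for every $q \ge 8$, a factor which occurs in codimension $q$ and in no smaller one.
\end{example}

\begin{example}
The factor $L^\infty(\SL_3(\Z_p)) \rtimes \SL_3(\Z)$ is full by~\cite{Cho}. The right translations by small congruence subgroups are outer, by the same argument as above, and give arbitrarily small nonabelian subgroups of its outer automorphism group. This persists after tensoring with $B(\ell^2)$. By Corollary~\ref{cor:codim}(2), the factor is not stably isomorphic to the algebra of any foliation.
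\end{example}

We finally show that a full foliation algebra need not determine the foliation uniquely. The isomorphism below is a Fourier transform, as in~\cite{OP} and~\cite[Section~5.5]{PV10}.

\begin{example}
\label{ex:duality}
Let $V$ be $\R^5$ with the quadratic form $x_1^2 + x_2^2 + x_3^2 + \sqrt{2}(x_4^2 + x_5^2)$, and $V'$ be $\R^5$ with the Galois conjugate form. Put $K = \SO(V)$, $K' = \SO(V')^\circ$, $G = V \rtimes K$ and $G' = V' \rtimes K'$. A torsion-free finite index subgroup $\Gamma_0$ of the special orthogonal group over $\Z[\sqrt{2}]$ is a cocompact lattice of $K \times K'$, dense in $K$. The lattice $\Xi = \Z[\sqrt{2}]^5$ of $V \times V'$ and its dual lattice $\Xi^*$ project injectively and densely to each factor. The groups $\Gamma_1 = \Xi \rtimes \Gamma_0$ and $\Gamma_2 = \Xi^* \rtimes \Gamma_0$ are cocompact lattices of $G \times G'$.

Put $M_i = \Gamma_i \backslash (G \times G')$. Let $F_1$ and $F_2$ be the foliations given by the fibers of the projections of $G \times G'$ to $K \times V$ and to $K \times V'$ respectively. Both are real analytic and of codimension $15$. Writing $\sim$ for stable isomorphism, we have
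\begin{align*}
W(M_1;F_1) \sim L^\infty(K \times V) \rtimes \Gamma_1 &\sim L^\infty\bigl(K \times (V \times V')/\Xi\bigr) \rtimes (V' \rtimes \Gamma_0) \\
&\simeq L^\infty(K \times V') \rtimes \Gamma_2 \sim W(M_2;F_2).
\end{align*}
The second step compares the quotients of $K \times V \times V'$ by the commuting free and proper actions of $V'$ and $\Xi$. The third is the Fourier transform on the torus $(V \times V')/\Xi$ and on the group $V'$. Since both foliation algebras are properly infinite, they are isomorphic.

This factor is full. Indeed, $G'$ has property (T) and acts ergodically on $M_1$ preserving a probability measure. So the action of $\Gamma_1$ on $G$ is strongly ergodic~\cite[Section~3]{Oza} and has property (T)~\cite[Section~3]{PV11}. The Fourier coefficients of a centralizing sequence give almost equivariant maps $G \to \ell^2(\Gamma_1 \setminus \{e\})$ for the conjugation representation, whose norms are asymptotically constant. If they do not tend to $0$, property (T) gives a nonzero equivariant map. Taking its largest coordinates gives an equivariant map $h$ from $G$ to the nonempty finite subsets of $\Gamma_1 \setminus \{e\}$. The invariant set $\{x \mid h(xg) = h(x)\}$ has positive measure for $g$ near $e$, so $h$ is constant by ergodicity and connectedness. This is impossible, as $\Gamma_1$ is dense in the connected centerless group $G$. So the sequence lies asymptotically in $L^\infty(G)$, and it is trivial by strong ergodicity.

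The two foliations are not measurably equivalent. Right translations embed the $15$-dimensional group $G$ in $\Out(\cR_{F_1})$. On the other hand, a $\Gamma_2$-invariant measurable vector field on $K \times V'$ does not depend on the $V'$-coordinate, as $\Xi^*$ is dense in $V'$. Its $V'$-component pushes the Haar measure of $K$ to a $\Gamma_0$-invariant probability measure on $V'$. Since $\Gamma_0$ is irreducible and unbounded on $V'$, Lemma~\ref{lem:metric} shows that this component vanishes. Thus $\dim \fv \le 10$ for $F_2$, and by Theorem~\ref{thm:dim} the group $G$ cannot embed continuously in $\Out(\cR_{F_2})$.
\end{example}

\begin{rmk}
We do not know whether the second assertion of Theorem~\ref{thm:countable} holds for factors which are neither full nor injective. By Proposition~\ref{prop:converse}, a proof could not in general proceed through unitary conjugacy.
\end{rmk}

\end{document}
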